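# Asymptotic Radiation Near the Ground State for the $L^2$-Critical Generalized KdV Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $H^1$ solutions of $u_t+(u_{xx}+u^5)_x=0$ that remain close in $L^2$ to the ground state $Q$, up to scaling and translation. We prove that every such solution splits, at the end of its lifespan, into one modulated soliton and a free wave, with an error tending to zero in $L^2(\mathbb R)$. No spatial decay and no blow-up rate are assumed. In particular, every finite-time blow-up solution with mass slightly above that of $Q$ concentrates exactly the mass of $Q$ and leaves a radiation profile $u^*\in L^2$. When the radiation is bounded in $H^1$, we compute its defect of compactness: it converges strongly in $H^1$ if and only if the scale satisfies $\lambda\lambda_t\to0$. This proves the conjecture of Martel, Merle and Raphaël that the radiation converges strongly in $H^1$ in the stable regime $\lambda(t)\sim\ell_0(T-t)$, and it gives
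$$E(u^*)=E(u_0)+\frac{\ell_0}{16}\|Q\|_{L^1}^2 .$$

## 1. Introduction

The $L^2$-critical generalized Korteweg–de Vries equation is
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\mathbb R).\tag{1.1}$$
It conserves the mass $\int u^2$ and the energy $E(u)=\frac12\int u_x^2-\frac16\int u^6$. Its solitary waves are built from
$$Q(y)=\frac{3^{1/4}}{\cosh^{1/2}(2y)},\qquad Q''+Q^5=Q,\qquad Q_{\lambda,x_0}(x)=\lambda^{-1/2}Q\Big(\frac{x-x_0}{\lambda}\Big).$$
We use the following local theory.

**Theorem 1.1** ([KPV]). *For $u_0\in H^1$, (1.1) has a unique maximal solution $u\in C([0,T);H^1)$ with $u,u_x\in L^5_xL^{10}_t$ on compact time intervals. Higher Sobolev regularity persists, and the solution depends continuously on $u_0$ in $H^1$ on compact subintervals of $[0,T)$. If $T<\infty$, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$.*

Solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are global. Just above this threshold, singularities form inside the tube
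$$\mathcal T_\delta=\Big\{f\in H^1:\ \inf_{\lambda>0,\ x_0\in\mathbb R}\|f-Q_{\lambda,x_0}\|_{L^2}<\delta\Big\}.$$
Merle [Me] proved that negative-energy solutions with slightly supercritical mass blow up in finite or infinite time. Martel and Merle [MM1] showed that blow-up solutions in this mass range converge weakly to $Q$ after rescaling. Martel, Merle and Raphaël obtained a full description for data in
$$\mathcal A_{\alpha_0}=\Big\{Q+\varepsilon_0:\ \|\varepsilon_0\|_{H^1}<\alpha_0,\ \int_{y>0}y^{10}\varepsilon_0^2<1\Big\}.$$

**Theorem 1.2** ([MMR1]). *Let $0<\alpha_0\ll\alpha^*\ll1$ and $u_0\in\mathcal A_{\alpha_0}$. Suppose that $T<\infty$ and that $u(t)\in\mathcal T_{\alpha^*}$ on $[0,T)$. Then there are $\ell_0>0$, $u^*\in H^1$ and parameters $\hat\lambda(t)\sim\ell_0(T-t)$, $\hat x(t)$ such that $u(t)-Q_{\hat\lambda(t),\hat x(t)}\to u^*$ in $L^2$ as $t\uparrow T$.*

Outside $\mathcal A_{\alpha_0}$, many other behaviors occur in the tube. They include blow-up in infinite time [MMR3], a continuum of finite-time rates [MMR3, Man, MP3], blow-up at a finite point [MP2, MP3], and flattening of the soliton [MP1]. Two questions have, to our knowledge, remained open.

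* Does every $H^1$ solution that stays in the tube have an asymptotic radiation profile?
* Is the convergence in Theorem 1.2 strong in $H^1$? This was conjectured in [MMR1]; see also [BGMY, §2.3].

We answer both affirmatively.

## 2. Main Result

### 2.1 Preliminaries and Motivation

Let
$$\Lambda f=\tfrac12f+yf',\qquad L=-\partial_y^2+1-5Q^4,\qquad U(t)=e^{-t\partial_x^3}.$$
A solution in a thin tube has a canonical decomposition (Lemma 4.1):
$$u(t)=Q_{\lambda(t),x(t)}+\tilde u(t),\qquad \tilde u(t,x)=\lambda^{-1/2}\varepsilon(t,y),\qquad y=\frac{x-x(t)}{\lambda(t)},\tag{2.1}$$
where $(\varepsilon,\Lambda Q)=(\varepsilon,y\Lambda Q)=0$. We call $\tilde u$ the radiation.

Our starting point is the work of Bozgan, Ghoul, Masmoudi and Yang [BGMY] on the cubic Zakharov–Kuznetsov equation. They view the radiation as a solution of a forced dispersive equation whose source is controlled through a virial estimate. They then show that the non-decaying tail of the first-order profile limits its regularity. In their setting the blow-up speed obeys $b_s+cb^2=0$ with $c<2$, and the limit does not belong to $H^{c/2}$.

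For (1.1) the corresponding constant is $c=2$, so $H^1$ is the borderline space. The tail profile that decides convergence in $H^1$ is the odd bounded function $Z$ defined by
$$(LZ)'=-\frac{4}{\|Q\|_{L^1}}\Lambda Q,\qquad (Z,y\Lambda Q)=0 .$$
It tends to $\pm1$ at $\pm\infty$ (Lemma 3.2).

### 2.2 Main Theorems

**Theorem 2.1.** *There is $\delta_0>0$ with the following property. Let $u$ be an $H^1$ solution with maximal time $T\in(0,\infty]$, and suppose that $u(t)\in\mathcal T_{\delta_0}$ for all $t\in[0,T)$.*

*(a) There is $u_+\in L^2$ such that*
$$\lim_{t\uparrow T}\big\|u(t)-Q_{\lambda(t),x(t)}-U(t)u_+\big\|_{L^2}=0,\qquad \|u_0\|_{L^2}^2=\|Q\|_{L^2}^2+\|u_+\|_{L^2}^2 .$$

*(b) If $T<\infty$, set $u^*=U(T)u_+$. As $t\uparrow T$,*
$$\tilde u(t)\to u^*\ \text{ in }L^2,\qquad u^2(t)-Q^2_{\lambda(t),x(t)}\to(u^*)^2\ \text{ in }L^1 .$$
*Moreover $\lambda(t)\|u_x(t)\|_{L^2}\to\|Q'\|_{L^2}$, and $x(t)$ has a limit in $(-\infty,+\infty]$.*

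*(c) If $u$ is bounded in $H^1$, then $u_+\in H^1$ and the convergence in (a) holds in $H^1$.*

**Corollary 2.2.** *There is $\alpha>0$ such that the following holds whenever $0<\|u_0\|_{L^2}^2\le\|Q\|_{L^2}^2+\alpha$. If $T<\infty$, or if $E(u_0)\le0$, then Theorem 2.1 applies to $u$ or $-u$ after a translation in time.*

**Theorem 2.3.** *In Theorem 2.1, suppose that $T<\infty$ and that $\tilde u(t)$ is bounded in $H^1$. Then $u^*\in H^1$, the function $\lambda\lambda_t$ is bounded, and*
$$\lim_{t\uparrow T}\Big\|\tilde u_x(t)-u^*_x-\frac{\|Q\|_{L^1}}{4}\,(\lambda\lambda_t)\;\lambda^{-1/2}Z'\Big(\frac{\cdot-x(t)}{\lambda}\Big)\Big\|_{L^2}=0.\tag{2.2}$$
*Hence $\tilde u(t)\to u^*$ in $H^1$ if and only if $\lambda\lambda_t\to0$. This condition holds whenever*
$$\sup_{t<T}\ \frac1{\lambda^2(t)}\int_{x>x(t)}\tilde u^2(t,x)\,dx<\infty.\tag{2.3}$$

**Theorem 2.4.** *In Theorem 1.2, with $\alpha_0$ small enough,*
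$$u(t)-Q_{\hat\lambda(t),\hat x(t)}\to u^*\quad\text{in }H^1,\qquad E(u^*)=E(u_0)+\frac{\ell_0}{16}\|Q\|_{L^1}^2 .$$

### 2.3 Detailed Comments

(1) For general $H^1$ data, the closest earlier result is the weak convergence in [MM1]. Strong $L^2$ convergence was known for $u_0\in\mathcal A_{\alpha_0}$ and for specially constructed solutions. Theorem 2.1(b) is the analogue for (1.1) of the mass quantization theorem of Merle and Raphaël [MR] for the critical Schrödinger equation.

(2) For $T=\infty$, Theorem 2.1(a) describes the solution on the whole line, whether the scale converges, shrinks or grows. In the soliton regime of [MMR1], part (c) turns local convergence into scattering in $H^1$. Results of this type for the subcritical quartic equation are due to Tao [T] and to Koch and Marzuola [KoM].

(3) Theorem 2.3 contains a Sobolev obstruction. We have $\lambda^2(t)\le2\int_t^T|\lambda\lambda_t|$. So $\tilde u$ can converge in $H^1$ only if $\sqrt{T-t}\,\|u_x(t)\|_{L^2}\to\infty$, and it is unbounded in $H^1$ if the lower limit of this quantity is zero. The rates $(T-t)^{-\nu}$ with $\nu<1/2$, found in [MP2, MP3], fall on the unbounded side. Thus $L^2$ cannot be replaced by $H^1$ in Theorem 2.1(b).

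(4) Nothing is claimed about solutions that leave the tube. The proofs use no numerical input. The blow-up analysis of [MMR1] is used only to verify the hypotheses of Theorem 2.3 in Section 8.

**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$. We set $V=5Q^4$ and $\|h\|_{\mathcal S(I)}=\|h\|_{L^5_xL^{10}_t(\mathbb R\times I)}$. The class $\mathcal Y$ consists of the smooth functions all of whose derivatives are bounded by a polynomial times $e^{-|y|}$. For $A\ge4$,
$$\sigma_A=\operatorname{sech}(y/A),\qquad \varphi_A=A\tanh(y/A),\qquad \mathcal N_A(f)=\int(f_y^2+f^2)\sigma_A^2 .$$
We abbreviate $\rho=\sigma_4$ and $\mathcal N=\mathcal N_4$. Note that
$$\varphi_A'=\sigma_A^2,\quad |\varphi_A|\le\min(A,|y|),\quad |y|\sigma_A\le A,\quad \rho\le\sigma_A,\quad 1-\sigma_A^2\le y^2/A^2 .$$
Constants implied by $\lesssim$ are universal. In particular, they do not depend on $A$.

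### 2.4 Outline of the Proof

*Virial estimate.* We first show that the local $H^1$ norm of $\varepsilon$ is square integrable in rescaled time, using only closeness in $L^2$. The coercive ingredient is Martel's identity for the dual linearized equation [Ma]; see also [MM2]. The use of a regularized dual virial together with a Kato-type estimate for $\varepsilon$ comes from [KM, KMM]. We regularize with the resolvent of $\partial_yL$, which commutes with the linearized flow.

*Forced equation.* As in [BGMY], and earlier in [MRS, La], we then apply Duhamel's formula to the radiation. Free waves satisfy a local smoothing estimate along the path of the soliton. By duality, the virial estimate is exactly the bound needed on the source.

*Tails.* At the level of one derivative the source is too large, by a logarithm in the stable regime. The divergence comes from two bounded profiles $Y$ and $Z$ that do not decay. After subtracting them, a second virial estimate closes. Energy conservation eliminates $Y$ in the limit, and $Z$ gives the defect in (2.2).

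### 2.5 Organization

Sections 3 and 4 contain the linear theory and the modulation equations. The virial estimate is proved in Section 5, and Theorem 2.1 in Section 6. Theorems 2.3 and 2.4 are proved in Sections 7 and 8. The appendices contain the weighted inequalities and the coercivity lemmas.

## 3. The Linearized Operator and its Tail Profiles

We recall standard facts; see [W] and [MMR1, §2].

**Lemma 3.1.** *We have $LQ'=0$, $L\Lambda Q=-2Q$, $(\Lambda Q,Q)=0$, $\int\Lambda Q=-\frac12\|Q\|_{L^1}$ and $(Q',y\Lambda Q)=\|\Lambda Q\|^2$. If $h\in\mathcal Y$ is even or odd and $(h,Q')=0$, then $Lf=h$ has a solution $f\in\mathcal Y$ of the same parity.*

Set $\mathcal L=\partial_yL$ and $\mathcal K=\operatorname{span}\{\Lambda Q,Q'\}$, so that $\mathcal L\mathcal K\subset\mathcal K$.

**Lemma 3.2.** *There are an even function $Y$ and an odd function $Z$ such that $Y',Z'\in\mathcal Y$, both tend to $1$ at $+\infty$, both are orthogonal to $\Lambda Q$ and $y\Lambda Q$, and*
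$$\mathcal LY\in\mathbb RQ',\qquad (Y,Q)=\tfrac14\|Q\|_{L^1},\qquad \mathcal LZ=-\frac4{\|Q\|_{L^1}}\Lambda Q .$$
*Let $\mathcal Z=\mathcal K+\operatorname{span}\{Y,Z\}$ and $(\phi_1,\phi_2,\phi_3,\phi_4)=(\Lambda Q,\,y\Lambda Q,\,Q,\,QZ)$. Then:*

*(i) if $f'\in L^2$ and $\mathcal Lf\in\mathcal K$, then $f\in\mathcal Z$;*

*(ii) the map $f\mapsto((f,\phi_j))_{1\le j\le4}$ is injective on $\mathcal Z$.*

*Proof.* Let $Y_1\in\mathcal Y$ be even with $LY_1=V$, so that $L(1+Y_1)=1$. Subtract from $1+Y_1$ its projection on $\Lambda Q$ to obtain $Y$. Then
$$(Y,Q)=-\tfrac12(1+Y_1,L\Lambda Q)=-\tfrac12\textstyle\int\Lambda Q=\frac14\|Q\|_{L^1}.$$

Let $H=-4\|Q\|_{L^1}^{-1}\int_0^y\Lambda Q$. This function is odd, tends to $1$ at $+\infty$, and is orthogonal to $Q'$. So $H-LH=H''+VH\in\mathcal Y$ is orthogonal to $Q'$. Choose an odd $Z_1\in\mathcal Y$ with $LZ_1=H-LH$. Then $L(H+Z_1)=H$, and we obtain $Z$ by adding to $H+Z_1$ the multiple of $Q'$ that makes it orthogonal to $y\Lambda Q$.

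For (i), subtracting multiples of $Z$, $\Lambda Q$ and $1+Y_1$ reduces to the case $Lf=0$. Since $f$ grows at most polynomially, its Wronskian with $Q'$ vanishes, so $f\in\mathbb RQ'$. For (ii), pairing successively with $\phi_1,\dots,\phi_4$ eliminates the coefficients of $\Lambda Q$, $Q'$, $Y$ and $Z$. ∎

The next two lemmas are proved in Appendix B.

**Lemma 3.3 (Virial form).** *On $H^{-5}$ there are a bounded symmetric bilinear form $J$ and a bounded nonnegative quadratic form $\mathcal D$ such that*
$$2J(f,\mathcal Lf)=-\mathcal D(f)\quad(f\in H^{-2}),\qquad J(\cdot,k)=0\quad(k\in\mathcal K),\qquad \{\mathcal D=0\}=\mathcal K .$$

**Lemma 3.4 (Coercivity).** *For each $\tau>0$ there is $C_\tau$ such that, for $g\in H^2$,*
$$\|\rho g\|^2\le\tau\|g\|_{H^1}^2+C_\tau\Big(\mathcal D(g)+\sum_{j=1}^2(g,\phi_j)^2\Big),\tag{3.1}$$
$$\|\rho g_y\|^2\le\tau\|g_y\|_{H^1}^2+C_\tau\Big(\mathcal D(\mathcal Lg)+\sum_{j=1}^4(g,\phi_j)^2\Big).\tag{3.2}$$

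Direct computation gives
$$[\sigma_A^2,\mathcal L]f=3\big((\sigma_A^2)'f_y\big)_y+\gamma f,\qquad \gamma=(\sigma_A^2)'''-(1-V)(\sigma_A^2)',\tag{3.3}$$
with $|\gamma|\lesssim A^{-1}\sigma_A^2$ and $|\gamma'|\lesssim A^{-2}\sigma_A^2+A^{-1}\rho$. We also have
$$\|\mathcal Lf\|_{H^{-2}}\lesssim\|f_y\|+\|\rho f\|,\qquad \|\mathcal Lf\|_{H^{-5}}\lesssim\|f\|_{H^{-2}}.\tag{3.4}$$

## 4. Modulation Equation

**Lemma 4.1.** *For small $\delta$, a solution with values in $\mathcal T_\delta$ has a unique decomposition (2.1) with $\|\varepsilon\|\lesssim\delta$. The parameters are $C^1$ in time and depend continuously on $u(t)\in L^2$. If $e=\hat\lambda^{1/2}u(t,\hat\lambda y+\hat x)-Q$ is small in $L^2$ for some $\hat\lambda,\hat x$, then*
$$|\lambda/\hat\lambda-1|+|x(t)-\hat x|/\hat\lambda\lesssim|(e,\phi_1)|+|(e,\phi_2)| .\tag{4.1}$$

This is the usual application of the implicit function theorem, as in [MM1]. The Jacobian at $Q$ is $\|\Lambda Q\|^2$ times the identity, and $u$ is $C^1$ in time with values in $H^{-2}$.

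Define the rescaled time by $ds/dt=\lambda^{-3}$, and set
$$m_1=\frac{\lambda_s}\lambda,\qquad m_2=\frac{x_s}\lambda-1,\qquad \mathrm{Mod}=|m_1|+|m_2|,\qquad N=(Q+\varepsilon)^5-Q^5-V\varepsilon .$$
Then
$$\varepsilon_s=\mathcal L\varepsilon-N_y+m_1\Lambda(Q+\varepsilon)+m_2(Q+\varepsilon)_y .\tag{4.2}$$
Pair (4.2) with $\phi_1$ and $\phi_2$. The resulting system for $(m_1,m_2)$ has matrix $\|\Lambda Q\|^2\,\mathrm{Id}+O(\delta)$. Since $|N|\lesssim Q^3\varepsilon^2+|\varepsilon|^5$, inequality (A.1) gives
$$\mathrm{Mod}\lesssim\|\rho\varepsilon\|+\int\rho^2|\varepsilon|^5\lesssim\|\rho\varepsilon\|+\delta^3\mathcal N(\varepsilon).\tag{4.3}$$

Since $E(Q)=0$ and $Q''+Q^5=Q$, conservation of energy reads
$$\lambda^2E(u_0)=-(\varepsilon,Q)+\lambda^2E(\tilde u)+O\Big(\int\rho^2(\varepsilon^2+|\varepsilon|^5)\Big).\tag{4.4}$$
This expansion does not use orthogonality. With (A.1) and $\int\varepsilon^6\lesssim\delta^4\|\varepsilon_y\|^2$, it yields
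$$\|\varepsilon_y\|^2\lesssim\lambda^2|E(u_0)|+\|\rho\varepsilon\| .\tag{4.5}$$

For a general function $h=\lambda^{-1/2}f(s,y)$, the equation $h_t+h_{xxx}=\lambda^{-7/2}F(s,y)$ is equivalent to
$$f_s=(f-f_{yy})_y+m_1\Lambda f+m_2f_y+F.\tag{4.6}$$

**Lemma 4.2 (Kato inequality).** *If $h$ is $C^1$ in time with values in $H^3$ and (4.6) holds, then*
$$\frac d{ds}\int\varphi_Af^2\le-\frac34\mathcal N_A(f)+A\,\mathrm{Mod}\,\|f\|\,\|\sigma_Af\|+2\int\varphi_AfF.\tag{4.7}$$

*Proof.* Differentiating $\int\varphi_A(y)h^2dx$, we find that the left side equals
$$-\int(3f_y^2+f^2)\varphi_A'+\int f^2\varphi_A'''-\int(m_1y+m_2)\varphi_A'f^2+2\int\varphi_AfF .$$
Now use $|\varphi_A'''|\le4A^{-2}\sigma_A^2$ and $|y|\sigma_A\le A$. ∎

## 5. Virial Estimate

**Proposition 5.1.** *Let $\delta$ be small. If $u(t)\in\mathcal T_\delta$ on an interval $I$, then*
$$\int_I\mathcal N(\varepsilon)\,ds\lesssim\delta^2 .\tag{5.1}$$

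*Proof.* By Theorem 1.1 and Lemma 4.1, we may assume that $I$ is compact and that $u$ takes values in $H^\infty$. Let $A\ge8$, and write $\sigma=\sigma_A$, $\varphi=\varphi_A$ and $n=\mathcal N_A(\varepsilon)$. By (4.3),
$$\mathrm{Mod}\,\|\sigma\varepsilon\|\lesssim n.\tag{5.2}$$

**Step 1: The mass functional.** The function $\varepsilon$ solves (4.6) with
$$F=m_1\Lambda Q+m_2Q'-\big((Q+\varepsilon)^5-Q^5\big)_y.\tag{5.3}$$
For $1\le k\le5$,
$$\int\varphi\varepsilon\,(Q^{5-k}\varepsilon^k)_y=\frac1{k+1}\int\big(\varphi(Q^{5-k})'-k\sigma^2Q^{5-k}\big)\varepsilon^{k+1}.$$
For $k=1$ this is $O(\|\rho\varepsilon\|^2)$. For $k\ge2$ it is $O(\delta n)$, by (A.1). The first two terms of (5.3) contribute $O(\mathrm{Mod}\,\|\rho\varepsilon\|)$. Hence (4.3), (4.7) and (5.2) give
$$\frac d{ds}\int\varphi\varepsilon^2\le-\frac34n+C_1\|\rho\varepsilon\|^2+CA\delta\,n,\tag{5.4}$$
with $C_1$ and $C$ independent of $A$.

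**Step 2: The dual functional.** Let $g=\sigma^2\varepsilon$. Then $g_s=\mathcal Lg+m_1\Lambda Q+m_2Q'+\mathcal E$, where
$$\mathcal E=[\sigma^2,\mathcal L]\varepsilon-(1-\sigma^2)(m_1\Lambda Q+m_2Q')+\sigma^2(m_1\Lambda\varepsilon+m_2\varepsilon_y)-\sigma^2N_y .$$
We estimate these four terms in order, using (3.3), $1-\sigma^2\le y^2/A^2$, $|y|\sigma\le A$, and $L^1\subset H^{-1}$ together with (A.1):
$$\|\mathcal E\|_{H^{-2}}\lesssim A^{-1}\|\sigma\varepsilon\|+A^{-2}\mathrm{Mod}+A\,\mathrm{Mod}\,\|\sigma\varepsilon\|+n .$$
Since $\|g\|\le\|\sigma\varepsilon\|\lesssim\delta$, Lemma 3.3 and (5.2) give
$$\frac d{ds}J(g,g)\le-\mathcal D(g)+C(A^{-1}+A\delta)\,n.\tag{5.5}$$

**Step 3: Conclusion.** We have $\|g\|_{H^1}^2\lesssim n$. By the orthogonality of $\varepsilon$,
$$\|\rho(\varepsilon-g)\|+|(g,\phi_1)|+|(g,\phi_2)|\lesssim A^{-2}\|\sigma\varepsilon\| .$$
So (3.1) yields
$$\|\rho\varepsilon\|^2\le C\big(\tau+(1+C_\tau)A^{-4}\big)n+2C_\tau\mathcal D(g).$$
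Set $\mathcal F=\int\varphi\varepsilon^2+2C_1C_\tau J(g,g)$. Choose $\tau$ small, then $A$ large, then $\delta$ small. By (5.4) and (5.5), $\mathcal F_s\le-\frac12n$. Since $|\mathcal F|\lesssim\delta^2$ and $\mathcal N(\varepsilon)\le n$, integration gives (5.1). ∎

## 6. Asymptotic Radiation: Strong Convergence in $L^2$

### 6.1 Linear Estimates Along the Soliton

We use two estimates from [KPV]:
$$\|U(t)\psi_0\|_{\mathcal S(\mathbb R)}+\|\partial_xU(t)\psi_0\|_{L^\infty_xL^2_t}\lesssim\|\psi_0\|.\tag{6.1}$$
The parameters $\lambda$, $x$, $s$, $y$ below are those of a solution as in Proposition 5.1.

**Lemma 6.1.** *Let $h\in C([t_0,t_1];L^2)$ solve*
$$h_t+h_{xxx}=G_x+\lambda^{-7/2}\big(F_0+F_1+\partial_yF_2\big)(s,y).$$
*For a time interval $I$, define*
$$M(I)^2=\|G\|_{L^1_xL^2_t}^2+\|F_0\|^2_{L^1_sL^2_y}+\|\rho^{-1}F_1\|_{L^2_{s,y}}^2+\|\rho^{-1}F_2\|_{L^2_{s,y}}^2,$$
*with all norms taken over $I$. Then*
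$$\|U(-t_1)h(t_1)-U(-t_0)h(t_0)\|\lesssim M([t_0,t_1]),\tag{6.2}$$
$$\|h\|_{\mathcal S([t_0,t_1])}\lesssim\|h(t_0)\|+M([t_0,t_1]).\tag{6.3}$$

*Proof.* Let $\psi_0$ be a Schwartz function with $\|\psi_0\|=1$, and write $U(t)\psi_0=\lambda^{-1/2}f(s,y)$. Apply (4.7) with $A=4$ and $F=0$. By (4.3) and (5.1),
$$\int\mathcal N(f)\,ds\lesssim1+\int\big(\|\rho\varepsilon\|+\mathcal N(\varepsilon)\big)\|\rho f\|\,ds\lesssim1+\Big(\int\mathcal N(f)\,ds\Big)^{1/2}.$$
Hence $\int\mathcal N(f)\,ds\lesssim1$. The pairing of $U(-t_1)h(t_1)-U(-t_0)h(t_0)$ with $\psi_0$ equals
$$-\iint G\,\partial_xU(t)\psi_0\,dx\,dt+\iint(F_0f+F_1f-F_2f_y)\,dy\,ds .$$
Together with (6.1), this proves (6.2).

For (6.3) we use the dyadic argument of Christ and Kiselev [CK], in the form given in [HHK]. We may assume $M=M([t_0,t_1])$ is finite and nonzero. By Minkowski's inequality, $M(I)^2$ is superadditive in $I$. Therefore $\omega(t)=M([t_0,t])^2$ is continuous and nondecreasing, and $\mathbf h(t)=U(-t)h(t)$ satisfies
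$$\|\mathbf h(t')-\mathbf h(t)\|^2\lesssim\omega(t')-\omega(t)\qquad(t\le t').$$
Choose nested partitions of $[t_0,t_1]$ into $2^k$ intervals, on each of which $\omega$ increases by $2^{-k}M^2$. Let $\mathbf h_k$ be the step function that takes on each interval the value of $\mathbf h$ at its left endpoint. Then $\mathbf h_k\to\mathbf h$ uniformly in $L^2$. Moreover, $\mathbf h_{k+1}-\mathbf h_k$ has at most $2^{k+1}$ steps, each of norm $O(2^{-k/2}M)$.

The quantity $\|\cdot\|_{\mathcal S(I)}^5$ is subadditive in $I$. So (6.1) gives
$$\|U(t)(\mathbf h_{k+1}-\mathbf h_k)\|_{\mathcal S}\lesssim2^{k/5-k/2}M .$$
Summing over $k$ and applying Fatou's lemma proves (6.3). ∎

### 6.2 Proof of Theorem 2.1

**Step 1: Existence of the limit.** The radiation solves $\tilde u_t+\tilde u_{xxx}=\lambda^{-7/2}F$, with $F$ given by (5.3). We have
$$|(Q+\varepsilon)^5-Q^5|\lesssim Q^4|\varepsilon|+|\varepsilon|^5 .$$
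A function bounded by a sum of two nonnegative functions splits into two pieces, each bounded by one of them. We split this term accordingly, and we split $m_1$ and $m_2$ according to (4.3). The equation then has the form in Lemma 6.1, with
$$|G|\lesssim|\tilde u|^5,\qquad\|F_0\|\lesssim\mathcal N(\varepsilon),\qquad\|\rho^{-1}F_1\|+\|\rho^{-1}F_2\|\lesssim\|\rho\varepsilon\| .$$
Consequently,
$$M(I)\lesssim\|\tilde u\|_{\mathcal S(I)}^5+\Big(\int_I\mathcal N(\varepsilon)\,ds\Big)^{1/2}.\tag{6.4}$$
The function $X(t)=\|\tilde u\|_{\mathcal S([0,t])}$ is finite and continuous, and $X(0)=0$. By (5.1) and (6.3), $X\lesssim\delta_0+X^5$. For small $\delta_0$, it follows that
$$\|\tilde u\|_{\mathcal S([0,T))}\lesssim\delta_0.\tag{6.5}$$
By dominated convergence, the right side of (6.4) with $I=[t,T)$ tends to zero as $t\uparrow T$. So (6.2) shows that $U(-t)\tilde u(t)$ converges in $L^2$. We call its limit $u_+$.

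**Step 2: The mass identity.** By (4.5), $\|u_x\|\lesssim|E(u_0)|^{1/2}+\lambda^{-1}$. Hence $T<\infty$ implies $\lambda\to0$.

We claim that $s\to\infty$ as $t\uparrow T$. Otherwise (4.3) and (5.1) would give $m_1\in L^1_s$. Then $\lambda$ would be bounded above and below, and $T=\int\lambda^3ds$ would be finite. This contradicts the previous paragraph.

Conservation of mass gives
$$\|u_0\|^2=\|Q\|^2+2(\varepsilon,Q)+\|\tilde u\|^2 .$$
So $(\varepsilon,Q)$ has a limit. Since it is square integrable in $s$, the limit is zero. This proves (a).

**Step 3: Finite-time blow-up.** If $T<\infty$, then $\tilde u\to u^*$ in $L^2$ and $\lambda\to0$. Therefore $\|\rho\varepsilon\|^2=\int\rho^2(y)\,\tilde u^2dx\to0$, which gives the convergence in $L^1$. By (4.5), $\|\varepsilon_y\|\to0$, so $\lambda\|u_x\|\to\|Q'\|$.

Finally, (4.3) gives $x_s\ge-C\lambda\,\mathcal N(\varepsilon)$, and the right side is integrable in $s$. So $x(t)$ has a limit in $(-\infty,+\infty]$. This proves (b).

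**Step 4: Bounded solutions.** Pairing $Q'+\varepsilon_y$ with $Q'$ shows that $\lambda\|u_x\|\gtrsim1$. So if $u$ is bounded in $H^1$, then $\lambda^{-1}$ is bounded. The function $\tilde u_x$ solves the Airy equation with source $\lambda^{-7/2}\lambda^{-1}F_y$, and
$$\big|\big((Q+\varepsilon)^5-Q^5\big)_y\big|\lesssim Q^4(|\varepsilon|+|\varepsilon_y|)+\varepsilon^4|\varepsilon_y|+|\varepsilon|^5 .$$
Splitting as in Step 1, we obtain
$$M(I)\lesssim\|\tilde u\|^4_{\mathcal S(I)}\|\tilde u_x\|_{\mathcal S(I)}+\sup\lambda^{-1}\Big(\|\tilde u\|^5_{\mathcal S(I)}+\Big(\int_I\mathcal N(\varepsilon)\,ds\Big)^{1/2}\Big).$$
By (6.3) and (6.5), $\|\tilde u_x\|_{\mathcal S([0,T))}<\infty$. Then (6.2) shows that $U(-t)\tilde u_x(t)$ converges in $L^2$. This proves (c). ∎

*Proof of Corollary 2.2.* We use the variational lemma of [Me, MM1]. For each $\delta>0$ there is $\alpha>0$ such that, if $0<\|f\|^2\le\|Q\|^2+\alpha$ and $E(f)\le\alpha\|f_x\|^2$, then $f$ or $-f$ belongs to $\mathcal T_\delta$.

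Under the assumptions of the corollary, this applies to $u(t)$ for all $t$ close to $T$. The sign is constant by continuity, because $\mathcal T_{\delta_0}$ and $-\mathcal T_{\delta_0}$ are disjoint. ∎

## 7. Strong Convergence in $H^1$ and the Sobolev Obstruction

Assume that $T<\infty$ and $\sup_t\|\tilde u\|_{H^1}<K$. Then $\|\varepsilon_y\|\le K\lambda$ and $\lambda\to0$. Fix $t_0$ such that $\lambda<1$ and $\|\varepsilon\|_{L^\infty}<\frac13$ on $[t_0,T)$, and work on this interval. Constants denoted by $C_K$ may depend on $K$, $T$ and $A$.

By (A.2) and (4.3),
$$|\varepsilon(y)|\lesssim K\lambda(1+|y|)^{1/2},\qquad\mathrm{Mod}\lesssim\|\rho\varepsilon\|\lesssim K\lambda.\tag{7.1}$$
Set $r=\mathcal N(\varepsilon)^{1/2}+\lambda^4$. Since $\lambda^8ds=\lambda^5dt$, Proposition 5.1 gives
$$\int r^2ds\le C_K.\tag{7.2}$$

### 7.1 Removal of the Tails

Write
$$\varepsilon=p+\eta,\qquad p=aZ+bY,\qquad a=\frac{(\varepsilon,QZ)}{(Z,QZ)},\qquad b=\frac{4(\varepsilon,Q)}{\|Q\|_{L^1}}.$$
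Then $\eta$ is orthogonal to $\phi_1,\dots,\phi_4$, and $|a|+|b|\lesssim K\lambda$. Define
$$z=\lambda^{-1}\eta_y,\qquad w(t,x)=\lambda^{-1/2}z(s,y)=\tilde u_x-\lambda^{-3/2}p'(y).$$
By (A.2),
$$\|z\|\lesssim K,\qquad\|\rho\eta\|\lesssim\lambda\|\rho z\|,\qquad\|\sigma_A\eta\|\lesssim A\lambda\|\sigma_Az\|.\tag{7.3}$$

Equation (4.2) becomes
$$\eta_s=\mathcal L\eta+q+m_1\Lambda\varepsilon+m_2\varepsilon_y-N_y,\qquad q=\mathcal Lp+m_1\Lambda Q+m_2Q'-p_s\in\mathcal Z.\tag{7.4}$$
Let $|q|$ denote a fixed norm on the four-dimensional space $\mathcal Z$. Pairing (7.4) with the $\phi_j$ and using Lemma 3.2(ii), we get
$$|q|\lesssim\|\rho\eta\|+\|\rho\varepsilon\|^2\lesssim\lambda\big(\|\rho z\|+Kr\big).\tag{7.5}$$

Differentiate (7.4) in $y$, using $\partial_y\Lambda=(\Lambda+1)\partial_y$. This shows that $z$ solves (4.6) with
$$F=-(5\varepsilon^4z)_y+F_1+\partial_yF_2,\tag{7.6}$$
where
$$\lambda F_1=q'+m_1(\Lambda+1)p'+m_2p'',\qquad \lambda F_2=-(V\eta)_y-(N-\varepsilon^5)_y-5\varepsilon^4p' .$$
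Only derivatives of $p$ and $q$ occur here, and these belong to $\mathcal Y$. Also $|(N-\varepsilon^5)_y|\lesssim\rho^4|\varepsilon|(|\varepsilon|+|\varepsilon_y|)$. Hence (7.1), (7.3) and (7.5) give
$$\sum_{j=1}^2\big\|(1+|y|)\rho^{-1}F_j\big\|\lesssim\|\rho z\|+Kr.\tag{7.7}$$

In the original variables,
$$w_t+w_{xxx}=-(5\tilde u^4w)_x+\lambda^{-7/2}(F_1+\partial_yF_2).$$
Thus Lemma 6.1 applies to $w$, with
$$M(I)\lesssim\|\tilde u\|_{\mathcal S(I)}^4\|w\|_{\mathcal S(I)}+\Big(\int_I\big(\|\rho z\|^2+K^2r^2\big)ds\Big)^{1/2}.\tag{7.8}$$

### 7.2 The Second Virial Estimate

**Proposition 7.1.** *We have $\displaystyle\int_{[t_0,T)}\|\rho z\|^2ds+\|w\|_{\mathcal S([t_0,T))}\le C_K$.*

*Proof.* Fix $t_1<T$ and approximate $u$ on $[t_0,t_1]$ by $H^\infty$ solutions. The approximations stay in the tube and satisfy the same strict bounds on $\|\tilde u\|_{H^1}$, $\lambda$ and $\|\varepsilon\|_{L^\infty}$. By Fatou's lemma, it suffices to prove the estimate for them on $[t_0,t_1]$.

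Let $A\ge8$, and write $\sigma=\sigma_A$, $\varphi=\varphi_A$ and $n=\mathcal N_A(z)$.

**Step 1: The mass functional.** Apply (4.7) to $z$. The first term of (7.6) contributes
$$5\int\sigma^2\varepsilon^4z^2-5\int\varphi\,(\varepsilon^4)_y\,z^2\le\frac n{16}+20A\,\Theta,\qquad\Theta=\int|\varepsilon|^3|\varepsilon_y|z^2 .$$
By (7.7) and $|\varphi|\le|y|$, the other terms of (7.6) contribute $O\big(n^{1/2}(\|\rho z\|+Kr)\big)$. The modulation term in (4.7) is at most $C_Kr\,n^{1/2}$. By Young's inequality,
$$\frac d{ds}\int\varphi z^2\le-\frac12n+C_2\|\rho z\|^2+C_K(r^2+\Theta),\tag{7.9}$$
with $C_2$ independent of $A$.

**Step 2: The dual functional.** Let $g=\lambda^{-1}\sigma^2\eta$ and $h=\mathcal Lg$. By (7.3) and (3.4),
$$\|g_y\|_{H^1}\lesssim n^{1/2},\qquad\|h\|_{H^{-2}}\lesssim\|\sigma z\|.$$
From (7.4),
$$h_s=\mathcal Lh+\lambda^{-1}\mathcal Lq+\mathcal L(\mathcal E_1+\mathcal E_2+\mathcal E_3),$$
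where $\mathcal Lq\in\mathcal K$ and
$$\mathcal E_1=\lambda^{-1}[\sigma^2,\mathcal L]\eta,\qquad\mathcal E_2=-\lambda^{-1}(1-\sigma^2)q,$$
$$\mathcal E_3=-m_1g+\lambda^{-1}\sigma^2(m_1\Lambda\varepsilon+m_2\varepsilon_y-N_y).$$

For $\mathcal E_1$, use (3.3). Apply the second bound in (3.4) to $((\sigma^2)'\eta_y)_y$, and the first to $\gamma\eta$. By (7.3),
$$\lambda\|\mathcal L\mathcal E_1\|_{H^{-5}}\lesssim A^{-1}\|\sigma\eta_y\|+A^{-2}\|\sigma\eta\|+A^{-1}\|\rho\eta\|\lesssim A^{-1}\lambda\|\sigma z\| .$$

For $\mathcal E_2$, note that $q$ is bounded, $q'\in\mathcal Y$ and $\|(\sigma^2)'\|\lesssim A^{-1/2}$. So (3.4) and (7.5) give
$$\|\mathcal L\mathcal E_2\|_{H^{-2}}\lesssim A^{-1/2}\big(\|\rho z\|+Kr\big).$$

For $\mathcal E_3$, (7.1) and (7.3) give
$$\|g\|+\lambda^{-1}\|\sigma^2\Lambda\varepsilon\|+\lambda^{-1}\|\sigma^2\varepsilon_y\|\le C_K,\qquad\lambda^{-1}\|\sigma^2N\|_{L^1}\le C_K\big(\|\rho\varepsilon\|+\lambda^4\big).$$
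Hence $\|\mathcal L\mathcal E_3\|_{H^{-5}}\lesssim\|\mathcal E_3\|_{H^{-2}}\le C_Kr$.

By Lemma 3.3 and Young's inequality,
$$\frac d{ds}J(h,h)\le-\mathcal D(h)+CA^{-1/2}n+C_Kr^2.\tag{7.10}$$

**Step 3: Combination.** By (7.3) and the orthogonality of $\eta$,
$$\|\rho(z-g_y)\|+\sum_{j=1}^4|(g,\phi_j)|\lesssim A^{-1}\|\sigma z\| .$$
So (3.2) yields
$$\|\rho z\|^2\le C\big(\tau+(1+C_\tau)A^{-2}\big)n+2C_\tau\mathcal D(h).$$
Set $\mathcal F=\int\varphi z^2+2C_2C_\tau J(h,h)$, so that $|\mathcal F|\le C_K$. Choose $\tau$ small and then $A$ large. By (7.9) and (7.10),
$$\mathcal F_s\le-\tfrac14n+C_K(r^2+\Theta).\tag{7.11}$$

**Step 4: The term $\Theta$.** Let $W=\|w\|_{\mathcal S([t_0,t_1])}$, which is finite. Changing variables and using Hölder's inequality,
$$\int\Theta\,ds=\iint|\tilde u|^3|\tilde u_x|\,w^2\,dx\,dt\le C_K\int\|w\|^{1/3}\|w\|_{L^5}^{5/3}dt\le C_KW^{5/3}.$$
The last step uses $T<\infty$. Integrating (7.11) and using (7.2), we get
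$$\int n\,ds\le C_K\big(1+W^{5/3}\big).$$
On the other hand, (6.3), (6.5) and (7.8) give
$$W^2\le C_K\Big(1+\int n\,ds\Big).$$
Since $\frac53<2$, both $W$ and $\int n\,ds$ are bounded by $C_K$. ∎

### 7.3 Proof of Theorem 2.3

By Proposition 7.1, the right side of (7.8) with $I=[t,T)$ tends to zero as $t\uparrow T$. So (6.2) shows that $w(t)$ converges in $L^2$. The difference $\tilde u_x-w=\lambda^{-3/2}p'(y)$ has $L^1$ norm $O(\lambda^{1/2})$. Therefore $u^*\in H^1$ and
$$w(t)\to u^*_x\quad\text{in }L^2.$$
Since $\lambda\to0$, it follows that $\|\rho z\|\to0$. By (7.3), (7.5) and (7.1),
$$\|\rho\eta\|+|q|=o(\lambda).\tag{7.12}$$

It remains to identify $a$ and $b$. The energy identity (4.4) and (7.1) give $b=O(\lambda^2)$. In the basis $(\Lambda Q,Q',Y,Z)$, the coefficient of $\Lambda Q$ in $q$ is $m_1-4a/\|Q\|_{L^1}$. Since $m_1=\lambda^2\lambda_t$, (7.12) gives
$$\theta:=\frac a\lambda=\frac{\|Q\|_{L^1}}4\,\lambda\lambda_t+o(1).$$
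In particular, $\lambda\lambda_t$ is bounded. Substituting into
$$\tilde u_x=w+\lambda^{-1/2}\Big(\theta Z'+\frac b\lambda Y'\Big)(y)$$
proves (2.2). Since $Z'\ne0$, convergence in $H^1$ is equivalent to $\lambda\lambda_t\to0$.

Finally, assume (2.3), which says that $\|\varepsilon/\lambda\|_{L^2(0,\infty)}\le C_0$ for some $C_0$. By (7.12) and the bound on $b$, we have $\varepsilon/\lambda-\theta Z\to0$ in $L^2_{\rm loc}$. So for every $R>0$,
$$\limsup_{t\uparrow T}|\theta(t)|\;\|Z\|_{L^2(0,R)}\le C_0 .$$
Because $Z\to1$ at $+\infty$, letting $R\to\infty$ gives $\theta\to0$. ∎

## 8. The Stable Blow-Up Regime

We recall the estimates behind Theorem 1.2. They are contained in [MMR1, §2 and Proposition 4.1], including the bound (H2) propagated there. For the solutions in Theorem 1.2,
$$e:=\hat\lambda^{1/2}u(t,\hat\lambda y+\hat x)-Q=\hat b\,\chi(|\hat b|^{3/4}y)P+\hat\varepsilon,\qquad\hat\varepsilon\perp Q,\ \Lambda Q,\ y\Lambda Q .$$
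Here $\chi$ is a smooth cut-off equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The profile $P$ satisfies $P'\in\mathcal Y$, $P(+\infty)=0$ and $(P,Q)=\frac1{16}\|Q\|_{L^1}^2$. Moreover $\|\hat\varepsilon\|$ is uniformly small when $\alpha_0$ is small, and
$$\frac{\hat b}{\hat\lambda^2}\to\ell_0,\qquad\|\hat\varepsilon_y\|^2+\int_0^\infty\hat\varepsilon^2\le C(u_0)\,\hat\lambda^2 .\tag{8.1}$$

*Proof of Theorem 2.4.* For small $\alpha_0$ and $t$ close to $T$, the function $e$ is small in $L^2$, so $u(t)\in\mathcal T_{\delta_0}$. Since $(e,\phi_1)$ and $(e,\phi_2)$ are $O(\hat\lambda^2)$, (4.1) gives
$$|\lambda/\hat\lambda-1|+|x(t)-\hat x|/\hat\lambda=O(\hat\lambda^2).$$
Put $\hat u=u-Q_{\hat\lambda,\hat x}$. It follows that
$$\|\tilde u-\hat u\|=O(\lambda^2),\qquad\|\tilde u_x-\hat u_x\|=O(\lambda).\tag{8.2}$$
By (8.1), $\hat u$ is bounded in $H^1$ and $\int_{x>\hat x}\hat u^2=O(\lambda^2)$. Also $|x(t)-\hat x|=O(\lambda^3)$. So $\tilde u$ is bounded in $H^1$ and satisfies (2.3). Theorem 2.3 and (8.2) show that $\hat u(t)\to u^*$ in $H^1$.

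Strong convergence and $\hat\lambda\to0$ give $\|\rho e_y\|=o(\hat\lambda)$. Applying (A.2) to $\hat\varepsilon$, we get $\|\rho e\|=o(\hat\lambda)$. Also $e$ is bounded in $L^\infty$. Now write (4.4) with the parameters $\hat\lambda,\hat x$ and divide by $\hat\lambda^2$:
$$E(u_0)=E(\hat u)-\frac{\hat b}{\hat\lambda^2}\big((P,Q)+o(1)\big)+o(1).$$
Letting $t\uparrow T$ gives $E(u^*)=E(u_0)+\frac{\ell_0}{16}\|Q\|_{L^1}^2$. ∎

## Appendix A. Weighted Inequalities

**Lemma A.1.** *For $A\ge4$, $2\le k\le6$ and $f\in H^1$,*
$$\int|f|^k\sigma_A^2\lesssim\|f\|^{k-2}\mathcal N_A(f).\tag{A.1}$$
*If $f'\in L^2$ and $(f,\Lambda Q)=0$, then*
$$|f(y)|\lesssim(1+|y|)^{1/2}\|f'\|,\qquad\|\sigma_Af\|\lesssim A\|\sigma_Af'\|.\tag{A.2}$$

*Proof.* Integrating $(\sigma_Af^2)'$ gives $\|\sigma_Af^2\|_{L^\infty}\lesssim\|f\|\,\mathcal N_A(f)^{1/2}$. This proves (A.1) for $k=6$. The case $k=2$ is trivial, and the others follow by Hölder's inequality.

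For (A.2), let $h=f-f(0)$. Integration by parts gives
$$\int_0^\infty e^{-2y/A}h^2\le A\int_0^\infty e^{-2y/A}|hh'|,$$
and similarly on $(-\infty,0)$. Hence $\|\sigma_Ah\|\lesssim A\|\sigma_Af'\|$. Since $\int\Lambda Q\neq0$, orthogonality gives $|f(0)|\lesssim\|\rho h\|\lesssim\|\rho f'\|$. Both claims follow, using $|h(y)|\le|y|^{1/2}\|f'\|$ and $\|\sigma_A\|^2=2A$. ∎

## Appendix B. Coercivity of the Virial Form

*Proof of Lemma 3.3.* Let $\mu=-Q'/Q=\tanh2y$. Then $\mu'=2(1-\mu^2)$ and $V=15(1-\mu^2)$, so
$$-\mu''+\mu-\mu V=7\mu^3-6\mu=\mu^3-3\mu\mu'.$$
For $v\in H^3$, integration by parts gives Martel's identity [Ma]:
$$-2\int\mu\,v\,Lv_y=3\int\mu'v_y^2+\int(-\mu''+\mu-\mu V)'v^2=3\int\mu'(v_y+\mu v)^2.\tag{B.1}$$

Write $\mathcal L=\mathcal L_0-\partial_y(V\,\cdot\,)$ with $\mathcal L_0=\partial_y-\partial_y^3$. For $\kappa>0$, the Fourier multiplier $(\kappa-\mathcal L_0)^{-1}\partial_y$ has norm at most $\kappa^{-2/3}$. Fix $\kappa$ large. By a Neumann series, $\kappa-\mathcal L$ is an isomorphism from $H^{k+3}$ to $H^k$ for all integers $|k|\le10$. Its inverse $\mathcal R$ commutes with $\mathcal L$ and maps $\mathcal K$ onto $\mathcal K$.

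Let $B=L\mathcal R^3$, which is bounded from $H^{-5}$ to $H^2$. Define
$$J(f,g)=\int\mu\,Bf\,Bg,\qquad\mathcal D(f)=3\int\mu'\big((Bf)_y+\mu Bf\big)^2 .$$
Since $B\mathcal L=L\partial_yB$, (B.1) gives $2J(f,\mathcal Lf)=-\mathcal D(f)$ for $f\in H^{-2}$.

If $k\in\mathcal K$, then $Bk\in\mathbb RQ$. So $J(f,k)$ is a multiple of
$$\int\mu Q\,Bf=-(Q',L\mathcal R^3f)=0 .$$
Finally, $\mathcal D(f)=0$ means that $Bf\in\mathbb RQ$. This is equivalent to $\mathcal R^3f\in\mathcal K$, and hence to $f\in\mathcal K$. ∎

*Proof of Lemma 3.4.* Suppose that (3.1) fails for some $\tau$. Then there are $g_n$ with $\|\rho g_n\|=1$ and $\|g_n\|_{H^1}^2\le1/\tau$, such that $\mathcal D(g_n)\to0$ and $(g_n,\phi_j)\to0$ for $j=1,2$. Along a subsequence, $g_n\rightharpoonup g$ in $H^1$.

By local compactness, $\|\rho g\|=1$. By weak lower semicontinuity, $\mathcal D(g)=0$, so $g\in\mathcal K$. Orthogonality to $\phi_1$ and $\phi_2$ forces $g=0$, a contradiction.

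Suppose that (3.2) fails. Then there are $g_n$ with $\|\rho g_n'\|=1$ and $g_n'$ bounded in $H^1$, such that $\mathcal D(\mathcal Lg_n)\to0$ and $(g_n,\phi_j)\to0$ for $1\le j\le4$. Since $\int\phi_1\ne0$, the values $g_n(0)$ are bounded, so $|g_n|\le C(1+|y|)^{1/2}$. Along a subsequence, $g_n\to g$ locally uniformly, $g_n'\rightharpoonup g'$ in $H^1$, and $\mathcal Lg_n\rightharpoonup\mathcal Lg$ in $H^{-1}$.

Then $\|\rho g'\|=1$, $\mathcal Lg\in\mathcal K$, and $g$ is orthogonal to $\phi_1,\dots,\phi_4$. Lemma 3.2 gives $g=0$, a contradiction. ∎
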